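\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,bbm,fullpage,enumitem,hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\ind}{\mathbbm 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\hW}{\widehat W}
\newcommand{\tP}{\widetilde\P}
\newcommand{\tE}{\widetilde\E}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Exact tails and critical moments for the directed polymer martingale}
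\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limit of the directed polymer martingale satisfies $\P(W_\infty^\beta>u)\sim cu^{-p^*}$ in the whole weak disorder phase, including the critical point, with no boundedness or non-lattice assumption on the environment. The supremum of the martingale has an exact power tail in both phases. We use the first result to prove a conjecture of Junk and Lacoin on the growth of $\E[(W_n^\beta)^{p^*}]$. We also show that weak disorder implies that all negative moments are bounded.
\end{abstract}

\maketitle

\section{The directed polymer model}

\subsection{Overview}

A \emph{directed polymer} is a random walk whose law is reweighted by an i.i.d.\ space-time environment. Its normalized partition function is a martingale. In the \emph{weak disorder} phase this martingale has a positive limit, and in the \emph{strong disorder} phase it tends to zero. For bounded environments, Junk \cite{J22} showed that weak disorder implies $L^p$-boundedness for some $p>1$ and boundedness of some negative moment, and that in strong disorder the tail of the supremum is at least $c/u$. Junk and Lacoin \cite{JL25} later found the upper tails up to multiplicative constants, for general environments.

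\smallskip Theorem~\ref{thm:main} below sharpens each of these statements. It gives asymptotic equivalents for the upper tails, it identifies the rate at which the first unbounded moment diverges, and it shows that there is no threshold for negative moments.

\subsection{Definition}

Let $d\ge1$ and $\beta>0$. Let $\omega=(\omega_{n,x})_{n\ge1,x\in\Z^d}$ be i.i.d.\ copies of a non-constant random variable $\omega_0$ with law $\P_0$. We assume throughout that
\begin{equation}\label{eq:exp}
\E[e^{b|\omega_0|}]<\infty\qquad\text{for all }b\ge0.
\end{equation}
Put $\xi_{n,x}\coloneqq e^{\beta\omega_{n,x}}/\E[e^{\beta\omega_0}]$ and $\F_n\coloneqq\sigma(\omega_{k,x}:k\le n)$. With $E$ denoting expectation for the simple random walk $X$ on $\Z^d$, the point-to-point and point-to-line partition functions are
\[
\hW_n(x)\coloneqq E\Big[\prod_{k=1}^n\xi_{k,X_k}\ind_{X_n=x}\Big],\qquad W_n=W_n^\beta\coloneqq\sum_x\hW_n(x).
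\]
The \emph{polymer measure} has density $W_n^{-1}\prod_{k\le n}\xi_{k,X_k}$ with respect to the law of $X$. Let $W_\infty\coloneqq\lim_nW_n$ and $W^*\coloneqq\sup_nW_n$. By a zero-one law, exactly one of the following holds:
\begin{align}
\P(W_\infty>0)&=1,\tag{WD}\label{eq:WD}\\
\P(W_\infty=0)&=1.\tag{SD}\label{eq:SD}
\end{align}
The \emph{critical exponent} is $p^*\coloneqq\sup\{q\ge1:\sup_n\E[W_n^q]<\infty\}$. It equals $1$ under \eqref{eq:SD}. Constants $c,C\in(0,\infty)$ may change from line to line and may depend on $d$, $\beta$, $\P_0$ and on parameters that have been fixed.

\subsection{Known results}

There is $\beta_{cr}\in[0,\infty]$, positive exactly when $d\ge3$, such that \eqref{eq:WD} holds if and only if $\beta\le\beta_{cr}$ \cite{CY06,JL24,JL26a}. If $0<\beta_{cr}<\infty$, then $p^*=1+2/d$ at $\beta_{cr}$ \cite{JL26a}. The upper bound on the environment in \cite{J22} was relaxed in \cite{FJ23} and removed in \cite{JL25}. Our proofs use the following results.

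\begin{thmx}\label{thm:known}
\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item \cite[Section 2]{JL25} Under \eqref{eq:WD}, we have $p^*\in[1+\frac2d,\infty)$, and each of $\P(W_\infty>u)$, $\P(W^*>u)$ and $\P(\sup_{n,x}\hW_n(x)>u)$ lies between $cu^{-p^*}$ and $Cu^{-p^*}$ for large $u$. Moreover, $\E[W_n^{p^*}]\le Cn$ for $n\ge1$.
\item \cite[Section 1.3]{JL26b} Under \eqref{eq:WD}, for every $q\in[1,p^*)$ there is $C$ such that $\E[\hW_n(x)^q]\le Cn^{-dq/2}e^{-|x|^2/(Cn)}$ for all $n\ge1$ and $x\in\Z^d$.
\item Under \eqref{eq:SD}, we have $\E[W_n^{1/2}]\le Ce^{-cn}$.
\end{enumerate}
\end{thmx}

For (iii), note that \eqref{eq:SD} implies $\lim_n\frac1n\E[\log W_n]<0$, by \cite{CV06,L10} for $d\le2$ and by \cite{JL24,JL26a} for $d\ge3$. The exponential concentration of $\frac1n\log W_n$ \cite{LW09} then gives $\P(W_n>e^{-cn})\le Ce^{-cn}$, and (iii) follows from the Cauchy--Schwarz inequality.

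\smallskip Junk and Lacoin \cite[Section 2]{JL25} conjectured that $\E[W_n^{p^*}]=n^{\kappa+o(1)}$ under \eqref{eq:WD}, where
\begin{equation}\label{eq:kappa}
\kappa\coloneqq\min\{1,\alpha\},\qquad\alpha\coloneqq\tfrac d2(p^*-1)-1\ge0.
\end{equation}
They checked this at the $L^2$-threshold, where $p^*=2$ and the moment can be computed.

\smallskip Concerning the lower tail, \cite{J22} bounds one small negative moment when the environment is bounded below, and the preprint \cite{BM22} addresses the same question for unbounded environments. As far as we know, negative moments of all orders have only been obtained for environments satisfying a concentration inequality, and not up to $\beta_{cr}$. See \cite{CH02} for the Gaussian case in the $L^2$-phase, and \cite{J23} for estimates beyond that phase under the assumption $p^*>1+2/d$.

\subsection{Exact tails and moments}

Our main result is the following.

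\begin{theorem}\label{thm:main}
\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item Under \eqref{eq:WD}, there are $c_\infty,c_*\in(0,\infty)$ such that
\[
\lim_{u\to\infty}u^{p^*}\P(W_\infty>u)=c_\infty,\qquad\lim_{u\to\infty}u^{p^*}\P(W^*>u)=c_*.
\]
Under \eqref{eq:SD}, the limit $\lim_{u\to\infty}u\,\P(W^*>u)$ exists and belongs to $(0,1]$.
\item Under \eqref{eq:WD}, with $\kappa$ as in \eqref{eq:kappa},
\[
\E\big[W_n^{p^*}\big]=n^{\kappa+o(1)}\qquad\text{as }n\to\infty.
\]
If $p^*>1+4/d$, then $cn\le\E[W_n^{p^*}]\le Cn$.
\item Under \eqref{eq:WD},
\[
\sup_n\E[W_n^{-q}]<\infty\qquad\text{for every }q>0.
\]
If in addition $\E[e^{\zeta(\omega_0^-)^2}]<\infty$ for some $\zeta>0$, then $\sup_n\P(W_n\le e^{-t})\le Ce^{-ct^2}$ for all $t>0$.
\end{enumerate}
\end{theorem}

Part (i) is a special case of Theorem~\ref{thm:general} below. All proofs are in Section~\ref{sec:proofs}.

\begin{remark}
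\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item Integrating the tail gives a sharp form of $L^p$-boundedness: as $q\uparrow p^*$,
\[
\sup_n\E[W_n^q]\sim\frac{p^*c_\infty}{p^*-q}.
\]
\item At $\beta_{cr}\in(0,\infty)$ we obtain $\P(W_\infty>u)\sim c_\infty u^{-1-2/d}$ and $\E[W_n^{1+2/d}]=n^{o(1)}$.
\item For polymers on trees, the analogue of part (i) comes with a non-lattice condition \cite{Liu00}. On $\Z^d$ no such condition is needed, even if $\omega_0$ takes only two values. The reason is given by Lemma~\ref{lem:box}.
\item The extra condition in part (iii) covers Gaussian environments and environments that are bounded below. In the Gaussian case the order $t^2$ is optimal, as one sees by lowering the $2d$ weights of the first step.
\end{enumerate}
\end{remark}

\subsection{Extensions and further research}

Our argument gives no closed formula for $c_\infty$ or $c_*$ and no rate of convergence. It also leaves the factor $n^{o(1)}$ undetermined when $p^*\le1+4/d$. The true growth of the critical moment at $\beta_{cr}$ seems particularly interesting, in view of the role of such moments in the study of the free energy \cite{L25}.

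\section{Tails for general initial conditions}

\subsection{Background}

Let $\ell$ be the cone of non-negative summable functions on $\Z^d$. We write $\|f\|$ for the $\ell^1$-norm, $\|f\|_q$ for the $\ell^q$-norm and $f(B)\coloneqq\sum_{x\in B}f(x)$. With $D$ the transition operator of $X$, we define a Markov chain on $\ell$ by
\[
f_0\coloneqq f,\qquad f_n(x)\coloneqq\xi_{n,x}\,Df_{n-1}(x).
\]
The initial condition $f=\delta_0$ gives $f_n=\hW_n$. The mass $\|f_n\|$ is a martingale, and we set
\[
W_\infty(f)\coloneqq\lim_n\|f_n\|,\qquad W^*(f)\coloneqq\sup_n\|f_n\|,\qquad\tau_u\coloneqq\inf\{n\ge0:\|f_n\|>u\}.
\]
A quantity evaluated at a stopping time is understood to be zero when that time is infinite. From now on we write $p\coloneqq p^*$.

\smallskip For products of finite random matrices, exact power tails follow from the renewal theory of Kesten \cite{K73}, see also \cite{G91}. Here the direction $f_n/\|f_n\|$ does not live in a compact space, and in weak disorder it spreads out. We therefore observe the chain only at the times $\tau_u$, and prove that
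\begin{enumerate}
\item[(a)] the rescaled profile $f_{\tau_u}/u$ is tight modulo translations,
\item[(b)] all subsequential limits of the rescaled tail are $p$-homogeneous functions of the initial condition.
\end{enumerate}
Step (b) is a Liouville property in the spirit of the Choquet--Deny theorem. It excludes periodic oscillations of the tail, and a second use of (a) excludes slow ones. Viewing the endpoint modulo translations goes back to \cite{MV16,BC20}. Localization at the times $\tau_u$, in the weaker sense that a large atom exists, is central in \cite{JL24,JL25}.

\subsection{Tightness and convergence}

\begin{theorem}\label{thm:general}
Assume one of the following:
\begin{enumerate}[label=(\roman*)]
\item \eqref{eq:WD} holds, $Y\in\{W_\infty,W^*\}$ and $f\in\ell\setminus\{0\}$;
\item \eqref{eq:SD} holds, $Y=W^*$ and $f=\delta_0$.
\end{enumerate}
Then $\lim_{u\to\infty}u^p\,\P(Y(f)>u)$ exists and belongs to $(0,\infty)$.
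\end{theorem}

By scaling, we may assume $\|f\|=1$. Let $\bar\ell$ be $\ell$ modulo translations, with the complete and separable metric $\dist(g,g')\coloneqq\inf_z\|g-g'(\cdot+z)\|$. Let $U$ be uniform on $[1,2]$ and independent of $\omega$. For $u\ge1$, define a measure on $\bar\ell$ by
\begin{equation}\label{eq:pi}
\pi_u(A)\coloneqq\E\big[\|f_\tau\|^p\,\ind_{f_\tau/u\in A}\big],\qquad\tau\coloneqq\tau_{Uu}.
\end{equation}

\begin{proposition}\label{prop:tight}
In the setting of Theorem~\ref{thm:general}, with $\|f\|=1$, the measures $\pi_u$ have bounded total mass, and $(\pi_{u_k})_k$ is tight for every sequence $u_k\to\infty$.
\end{proposition}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminary estimates}

For all $f\in\ell$ and $u>0$,
\begin{equation}\label{eq:weak}
\P(W^*(f)>u)\le C\|f\|^pu^{-p}.
\end{equation}
Under \eqref{eq:SD} this is Doob's inequality. Under \eqref{eq:WD}, take $\|f\|=1$. Since $W^*(f)\le\sum_xf(x)W^*(\delta_x)$, Jensen's inequality and Theorem~\ref{thm:known}(i) give $\E[(W^*(f)-u)^+]\le\E[(W^*-u)^+]\le Cu^{1-p}$, which implies \eqref{eq:weak}.

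Let $I_n\coloneqq\|f_n\|_2^2$ and $\Delta_n\coloneqq\|f_{n+1}\|-\|f_n\|=\sum_xDf_n(x)(\xi_{n+1,x}-1)$. Then
\begin{equation}\label{eq:incr}
\E\big[|\Delta_n|^r\,\big|\,\F_n\big]\le C_rI_n^{r/2}\quad(r\ge2),\qquad\E\big[(\Delta_n^-)^2\,\big|\,\F_n\big]\ge cI_n.
\end{equation}
The first bound is the Marcinkiewicz--Zygmund inequality. For the second, $\|Df_n\|_2\ge\|f_n\|_2/(2d)$ shows that the conditional variance of $\Delta_n$ is at least $cI_n$. H\"older's inequality and the case $r=4$ then give $2\E[\Delta_n^-|\F_n]=\E[|\Delta_n|\,|\F_n]\ge cI_n^{1/2}$.

The first part of the next lemma is a version of the overshoot estimate of \cite{JL25} for general $f$, and the last part is also contained in \cite{JL25}.

\begin{lemma}\label{lem:over}
\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item If $q>p$, $q\ge2$ and $\|f\|\le u$, then $\E[\|f_{\tau_u}\|^q]\le C_q\|f\|^pu^{q-p}$.
\item Under \eqref{eq:WD}, $\E[(\sum_n\|\hW_n\|_2^2)^{1/2}]<\infty$.
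\item Under \eqref{eq:SD}, $\P(W^*>u)\ge c/u$ for $u\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $e^{-y}\ge1-y+(y^-)^2/2$ and \eqref{eq:incr} we get $\E[e^{-\|f_{n+1}\|}-e^{-\|f_n\|}|\F_n]\ge ce^{-\|f_n\|}I_n$. Summing over $n$ and rescaling,
\[
\E\Big[\sum_nI_n\ind_{\|f_n\|\le v}\Big]\le Cv^2\qquad\text{for all }f\in\ell,\ v>0.
\]
Now let $\|f\|=1$. For $v\in\{1,2,4,\dots\}$ put $Q_v\coloneqq\sum_{n\ge\tau_{v/2}}I_n\ind_{\|f_n\|\le v}$. Every $n$ contributes to $Q_v$ for the smallest such $v$ with $v\ge\|f_n\|$. By the Markov property,
\begin{equation}\label{eq:Qv}
\E[Q_v|\F_{\tau_{v/2}}]\le Cv^2\ind_{\tau_{v/2}<\infty}.
\end{equation}
We have $\|f_{\tau_u}\|^q\le2^q(u^q\ind_{\tau_u<\infty}+\sum_{n<\tau_u}|\Delta_n|^q)$ and $I_n\le\|f_n\|^2$. Hence \eqref{eq:weak}, \eqref{eq:incr} and \eqref{eq:Qv} give
\[
\E[\|f_{\tau_u}\|^q]\le Cu^{q-p}+C\sum_{v<2u}v^{q-2}\E[Q_v]\le Cu^{q-p},
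\]
which is (i). The expectation in (ii) is at most $\sum_v\E[Q_v^{1/2}]\le C\sum_vv^{1-p}<\infty$. Under \eqref{eq:SD}, $W_n\ind_{n<\tau_u}$ is bounded and tends to zero, so $\E[W_{\tau_u}]=1$. Thus (iii) follows from (i) with $q=2$ and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Tightness}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
By Lemma~\ref{lem:over}(i) with $q=2p$,
\begin{equation}\label{eq:CS}
\pi_u(A)^2\le Cu^p\,\P(\tau<\infty,\ f_\tau/u\in A).
\end{equation}
In view of \eqref{eq:weak}, the masses are bounded. Let $\K_{R,L}\subset\bar\ell$ be the compact set given by the functions of mass at most $L$ supported in $[-R,R]^d$. Since $\bar\ell$ is complete and separable, it suffices to find, for each $\eps\in(0,1)$, numbers $R,L$ such that
\begin{equation}\label{eq:goal}
\limsup_{u\to\infty}\pi_u\big(\dist(\cdot,\K_{R,L})>\eps\big)\le\eps.
\end{equation}

\smallskip\textbf{Weak disorder}: We first show that for $0<s\le\eps/4$ there are $R,L$ such that
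\begin{equation}\label{eq:onepiece}
\sup_{\|g\|\le s}\P\big(\tau_U<\infty,\ \dist(g_{\tau_U},\K_{R,L})>\eps\big)\le C(s/\eps)^{2p},
\end{equation}
with $C$ independent of $s$ and $\eps$. Here $\tau_U$ refers to the chain started from $g$. We discard three events, each of probability at most $s^{2p}$.
\begin{itemize}[leftmargin=.7cm]
\item The first is $\{W^*(g)>L\}$, where $L\coloneqq s^{-2p}$.
\item The second is $\{T<\tau_U<\infty\}$ for a large $T$. Since $U$ is uniform, its probability is at most
\[
\E\Big[W^*(g)-\max_{n\le T}\|g_n\|\Big]\le\E\Big[\sup_{n\ge T}|W_n-W_T|\Big],
\]
which tends to zero as $T\to\infty$ because $W^*$ is integrable.
\item Let $g'\coloneqq g\ind_{g\le\eta}$. The third event is $\{\max_{n\le T}\|g'_n\|>\eps/2\}$. Since $\E[\|g'_n\|_2^2]\le C^n\|g'\|_2^2\le C^n\eta$, Doob's $L^2$-inequality makes its probability as small as needed for small $\eta$.
\end{itemize}
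The support of $g-g'$ has at most $1/\eta$ points. Join two of them if their $\ell^\infty$-distance is at most $2T$, and write $g-g'=\sum_ig^i$ according to the connected components. The processes $(g^i_n)_{n\le T}$ are independent. Each is supported in a translate of $[-R,R]^d$, where $R\coloneqq2T/\eta+T$.

Suppose that the event in \eqref{eq:onepiece} occurs and none of the discarded events does. Put $m_i\coloneqq\|g^i_{\tau_U}\|$, $m\coloneqq\sum_im_i$ and $m'\coloneqq m-\max_im_i$. Then $m'>\eps/2$. Colour the components red or blue by independent fair coins. The product of the red and the blue mass is at most $mm'$, and its mean over the colouring is $\frac14\sum_im_i(m-m_i)\ge mm'/4$. So with probability at least $1/8$ this product is at least $mm'/8$, and then both masses exceed $\eps/16$. On the other hand, for a fixed colouring the two colours evolve independently up to time $T$. By \eqref{eq:weak}, both exceed $\eps/16$ by that time with probability at most $C(s/\eps)^{2p}$. This proves \eqref{eq:onepiece}.

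Now let $\delta>0$ be small, $s\coloneqq\delta^{3/4}$, $u\ge1/\delta$ and $\sigma\coloneqq\tau_{\delta u}$. Lemma~\ref{lem:over}(i) with $q=8p$ gives $u^p\P(\|f_\sigma\|>su)\le C\delta^p$. On $\{\sigma<\infty,\|f_\sigma\|\le su\}$ we apply \eqref{eq:onepiece} to $g=f_\sigma/u$. Since $u^p\P(\sigma<\infty)\le C\delta^{-p}$,
\[
u^p\,\P\big(\tau<\infty,\ \dist(f_\tau/u,\K_{R,L})>\eps\big)\le C\delta^p+C\eps^{-2p}\delta^{p/2}.
\]
For small $\delta$, this and \eqref{eq:CS} imply \eqref{eq:goal}.

\smallskip\textbf{Strong disorder}: We use the spine representation of the size-biased law, as in \cite{B04,JL24}. Under $\tP$, the path $X$ is a simple random walk. Given $X$, the environment is independent, with law $\P_0$ off the path and law proportional to $e^{\beta w}\P_0(\dd w)$ on it. Then $\tE[F(\omega,X_n)]=\E[\sum_x\hW_n(x)F(\omega,x)]$ whenever $F(\cdot,x)\ge0$ is $\F_n$-measurable. In particular, $\pi_u(A)=\tP(\tau<\infty,\hW_\tau/u\in A)$.

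Let $S_{k,n}$ be the point-to-point partition function from $(k,X_k)$ to $(n,X_n)$, and $S_n\coloneqq S_{0,n}$. Let $V_{k,n}$ be the partition function of the paths from $(k,X_k)$ to time $n$ that avoid $X$ at times $k+1,\dots,n$. Splitting a path at its last meeting with $X$ gives
\begin{equation}\label{eq:spine}
W_n=\sum_{k=0}^nS_kV_{k,n}.
\end{equation}
We have $S_n\ge S_kS_{k,n}$ and $\tE[V_{0,n}]\le1$. By Theorem~\ref{thm:known}(iii),
\[
\tE[S_n^{-1/2}]=\sum_x\E[\hW_n(x)^{1/2}]\le(2n+1)^d\,\E[W_n^{1/2}]\le Ce^{-cn}.
\]
The path and the environment seen from $(k,X_k)$ have law $\tP$ and are independent of the past. Restarting at the first $k$ with $S_k\ge t$, we thus get, for all $t,r>0$,
\begin{equation}\label{eq:green}
\sum_k\tP(t\le S_k\le rt)\le\sum_j\tP(S_j\le r)\le Cr^{1/4}.
\end{equation}

Condition on $U$ and put $w\coloneqq Uu$. Suppose that $\tau=n$ and that $\hW_n$ has mass more than $w/R$ outside $X_n+[-2R,2R]^d$, where $R\in\N$. The terms of \eqref{eq:spine} with $k\ge n-R$ do not contribute to this mass. Since $\sum_{j>R}j^{-2}\le1/R$, there is $j>R$ such that $k=n-j$ satisfies
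\[
S_kV_{k,k+j}>wj^{-2}\qquad\text{and}\qquad S_kS_{k,k+j-1}\le W_{n-1}\le w.
\]
The pair $(V_{k,k+j},S_{k,k+j-1})$ is independent of $S_k$ and distributed as $(V_{0,j},S_{j-1})$. Summing over $k$ with \eqref{eq:green} and using the Cauchy--Schwarz inequality, the probability of this event is at most
\[
C\sum_{j>R}\tE\big[(j^2V_{0,j}/S_{j-1})^{1/4}\big]\le C\sum_{j>R}j^{1/2}e^{-cj}.
\]
This tends to zero as $R\to\infty$, uniformly in $u$. Finally, $\pi_u(\|\cdot\|>L)\le C/L$ by Lemma~\ref{lem:over}(i), and \eqref{eq:goal} follows.
\end{proof}

\subsection{Convergence of the tail}

Fix $\eps_0\in(0,1)$, let $\varphi(x)\coloneqq\min\{1,(x-1)^+/\eps_0\}$, and define
\[
\Phi_v(g)\coloneqq v^p\,\E[\varphi(Y(g)/v)],\qquad g\in\ell,\ v>0.
\]
These functions are translation invariant and satisfy
\begin{equation}\label{eq:equi}
\Phi_v(g)\le C\|g\|^p,\qquad|\Phi_v(g)-\Phi_v(g')|\le C(1+\|g\|+\|g'\|)^p\|g-g'\|^{1/2}.
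\end{equation}
The first bound is \eqref{eq:weak}. For the second we may assume $a\coloneqq\|g-g'\|\le1$, and we use $|Y(g)-Y(g')|\le W^*(|g-g'|)$. The event $\{W^*(|g-g'|)>v\sqrt a\}$ has probability at most $Ca^{p/2}v^{-p}$. Outside it, the two values of $\varphi$ differ by at most $\sqrt a/\eps_0$, and both vanish unless $W^*(g+g')>v$.

Let $\HH$ be the set of pointwise limits of $\Phi_{v_k}$ along sequences $v_k\to\infty$. By \eqref{eq:equi} and the Arzel\`a--Ascoli theorem, $\HH$ is non-empty, compact and metrizable for pointwise convergence, and the convergence is uniform on compact subsets of $\bar\ell$. Since $t^{-p}\Phi_v(tg)=\Phi_{v/t}(g)$, the set $\HH$ is invariant under
\[
H\mapsto H^{(t)}\coloneqq t^{-p}H(t\,\cdot),\qquad t>0.
\]
Every $H\in\HH$ satisfies \eqref{eq:equi}. From $Y(g)\ge g(x)Y(\delta_x)$ and the lower bounds in Theorem~\ref{thm:known}(i) and Lemma~\ref{lem:over}(iii), we also get
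\begin{equation}\label{eq:Hlow}
H(g)\ge c\|g\|_\infty^p.
\end{equation}
Let $\sigma\le\tau_u$ be a stopping time, with $\|g\|\le u\le v$. As $\varphi$ vanishes on $[0,1]$, the Markov property gives $\Phi_v(g)=\E[\Phi_v(g_\sigma)]$. By Lemma~\ref{lem:over}(i) and dominated convergence,
\begin{equation}\label{eq:harm}
H(g)=\E[H(g_\sigma)]\qquad\text{for all }H\in\HH.
\end{equation}
The case $\sigma=1$ shows that $(H(g_n))_n$ is a martingale.

The next lemma takes the place of a non-lattice assumption.

\begin{lemma}\label{lem:box}
There is a set $\mathcal C$ that generates a dense subgroup of $((0,\infty),\times)$ and has the following property. For all $\gamma\in\mathcal C$ and $g\in\ell\setminus\{0\}$, there are points $g^n$ in the support of the law of $g_{2n}$ such that $\gamma^{-n}g^n$ converges in $\ell$ to a non-zero limit.
\end{lemma}

\begin{proof}
Choose $0<a<b$ in the support of $\xi_{1,0}$. For a box $B$ let $V\coloneqq a+(b-a)\ind_B$, viewed as a multiplication operator, and $g^n\coloneqq(VD)^{2n}g$. If $g$ has finite support, then $g^n$ is in the support of $g_{2n}$, as we see by forcing finitely many weights to be close to $V$. For general $g$ we split off a part of small mass $\delta$. Given the forcing, its expected contribution is at most $(b+1)^{2n}\delta$, so the conclusion is the same.

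The self-adjoint operator $S\coloneqq V^{1/2}DV^{1/2}$ on $\ell^2(\Z^d)$ is a finite rank perturbation of $aD$. Its spectrum outside $[-a,a]$ therefore consists of isolated eigenvalues. Its norm $\Lambda_B$ satisfies
\[
b\,\langle\ind_B,D\ind_B\rangle/|B|\le\Lambda_B\le b,
\]
so $\Lambda_B\to b$ as $B\uparrow\Z^d$. Let $B$ be so large that $\Lambda\coloneqq\Lambda_B>a$. Since $S$ has non-negative entries and is irreducible, $\Lambda$ is an eigenvalue with a strictly positive eigenvector. Moreover $\Lambda<b$, because $\|D\chi\|_2<\|\chi\|_2$ for all $\chi\neq0$. So the numbers $\Lambda_B$ tend to $b$ without reaching it, and the set $\mathcal C$ of their squares generates a dense subgroup.

By the spectral theorem, $\Lambda^{-2n}g^n=V^{1/2}(S/\Lambda)^{2n}V^{-1/2}g$ converges in $\ell^2$. The limit is non-zero, since $V^{-1/2}g$ is not orthogonal to the positive eigenvector. To get convergence in $\ell^1$, write
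\[
(VD)^{2n}g=(aD)^{2n}g+(b-a)\sum_{j=0}^{2n-1}(aD)^j\ind_BD(VD)^{2n-1-j}g.
\]
After division by $\Lambda^{2n}$, the first term tends to zero. The $j$-th summand converges in $\ell^1$ and has norm at most $C(a/\Lambda)^j$, so dominated convergence applies.
\end{proof}

\begin{lemma}\label{lem:hom}
For $f$ as in Proposition~\ref{prop:tight}, we have $H^{(t)}(f)=H(f)$ for all $H\in\HH$ and $t>0$.
\end{lemma}

\begin{proof}
Since $\HH$ is invariant under rescaling and $t\mapsto H^{(t)}(f)$ is continuous, it suffices to treat $t=\gamma\in\mathcal C$. Let $J_H\coloneqq(HH^{(\gamma)})^{1/2}$. By the Cauchy--Schwarz inequality, $j_H(g)\coloneqq J_H(g)-\E[J_H(g_1)]\ge0$. Define
\[
\Gamma_H(g)\coloneqq\E\Big[\sum_{n\ge0}j_H(g_n)\Big]=\sup_n\big(J_H(g)-\E[J_H(g_n)]\big)\le J_H(g).
\]
By \eqref{eq:equi}, each term in the supremum is continuous in $(H,g)\in\HH\times\bar\ell$. Hence $\Gamma$ is lower semicontinuous.

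We claim that $\Gamma_H(g)=0$ implies $H^{(\gamma)}(g)=H(g)$. Let $g\ne0$ and $r\coloneqq H^{(\gamma)}(g)/H(g)$. If $\Gamma_H(g)=0$, there is equality in the Cauchy--Schwarz inequality, so $H^{(\gamma)}(g_n)=rH(g_n)$ almost surely for all $n$. By continuity, $H^{(\gamma)}(g^n)=rH(g^n)$ for the points $g^n$ of Lemma~\ref{lem:box}. Let $\psi\coloneqq\lim_n\gamma^{-n}g^n$ and $x_n\coloneqq H^{(\gamma^n)}(\psi)$. The equicontinuity of $\HH$ gives $x_{n+1}=rx_n+o(1)$. By \eqref{eq:equi} and \eqref{eq:Hlow}, $(x_n)$ is bounded away from zero and infinity. This forces $r=1$.

Let $\delta>0$. By Proposition~\ref{prop:tight}, there is a compact $\K$ with $\pi_u(\K^c)\le\delta$ for all integers $u\ge1$. On the compact subset of $\HH\times\K$ where $|H^{(\gamma)}(g)-H(g)|\ge\delta$, the function $\Gamma$ is positive, hence bounded away from zero. So there is $A<\infty$ such that
\begin{equation}\label{eq:defect}
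|H^{(\gamma)}(g)-H(g)|\le\delta+A\,\Gamma_H(g)\qquad\text{for all }H\in\HH,\ g\in\K.
\end{equation}
Now fix $H$, and let $\tau$ be as in \eqref{eq:pi}. We apply \eqref{eq:defect} to $H^{(u)}$ and $f_\tau/u$, noting that $u^p\Gamma_{H^{(u)}}(g)=\Gamma_H(ug)$. Together with \eqref{eq:harm}, this gives
\begin{align*}
|H^{(\gamma)}(f)-H(f)|&\le\E\big[|H^{(\gamma)}(f_\tau)-H(f_\tau)|\big]\\
&\le C\pi_u(\K^c)+\delta u^p\,\P(\tau<\infty)+A\,\E[\Gamma_H(f_\tau)]\\
&\le C\delta+A\,\E\Big[\ind_{W^*(f)>u}\sum_nj_H(f_n)\Big].
\end{align*}
The sum is integrable, so the last term vanishes as $u\to\infty$. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\|f\|=1$ and choose $v_k\to\infty$ with $\Phi_{v_k}\to H$. Let $w_k\to\infty$ be any sequence along which $\Phi_{w_k}(f)$ converges. Passing to a subsequence of $(w_k)$, we can assume that $u_k\coloneqq w_k/v_k\to\infty$. With $\tau=\tau_{Uu_k}$ and $k$ large, the Markov property, Lemma~\ref{lem:hom} and \eqref{eq:harm} give
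\[
\Phi_{w_k}(f)=u_k^p\,\E[\Phi_{v_k}(f_\tau/u_k)],\qquad H(f)=H^{(1/u_k)}(f)=u_k^p\,\E[H(f_\tau/u_k)].
\]
Consequently,
\[
|\Phi_{w_k}(f)-H(f)|\le\int\frac{|\Phi_{v_k}(g)-H(g)|}{\|g\|^p}\,\pi_{u_k}(\dd g).
\]
The measures are tight and carried by $\{\|g\|\ge1\}$. On this set the integrand is bounded and tends to zero uniformly on compacts. Hence $\Phi_v(f)\to H(f)\in(0,\infty)$ as $v\to\infty$. Finally, $\ind_{x>1+\eps_0}\le\varphi(x)\le\ind_{x>1}$ implies
\[
\limsup_{u\to\infty}u^p\,\P(Y(f)>u)\le(1+\eps_0)^pH(f)\le(1+\eps_0)^p\liminf_{u\to\infty}u^p\,\P(Y(f)>u),
\]
and $\eps_0$ is arbitrary.
\end{proof}

Taking $f=\delta_0$ proves Theorem~\ref{thm:main}(i). The limit under \eqref{eq:SD} is at most $1$ by Doob's inequality.

\subsection{The critical moment}

Assume \eqref{eq:WD}. By Theorem~\ref{thm:general} we can define
\[
h(g)\coloneqq\lim_{u\to\infty}u^p\,\P(W_\infty(g)>u)=(p-1)\lim_{u\to\infty}u^{p-1}\E[(W_\infty(g)-u)^+].
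\]
This function is $p$-homogeneous, monotone, convex and translation invariant. For $Y=W_\infty$, the only element of $\HH$ is a constant multiple of $h$. So $c\|g\|_\infty^p\le h(g)\le C\|g\|^p$, and $h$ satisfies \eqref{eq:harm}. Both bounds on $\E[W_n^p]$ will come from the identity $\E[h(\hW_n)]=h(\delta_0)$.

Let $s(g)\coloneqq\E[(\sum_{n\ge0}\|g_n\|_2^2)^{1/2}]$. The following is an instance of the Garsia--Neveu lemma.

\begin{lemma}\label{lem:garsia}
For every $r>1$, $f\in\ell$ and stopping time $\sigma$,
\[
\Big\|\sup_{n\le\sigma}\big|\|f_n\|-\|f\|\big|\Big\|_{L^r}\le C_r\Big\|\sup_{n<\sigma}s(f_n)\Big\|_{L^r}.
\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume $\sigma\le N$. Let $A_n\coloneqq(\sum_{k<n\wedge\sigma}I_k)^{1/2}$. By the Burkholder--Rosenthal inequalities \cite{B73} and \eqref{eq:incr}, the left side is at most $C_r\|A_N\|_{L^r}$. Summation by parts gives
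\[
A_N^r\le r\sum_{n<N}(A_{n+1}-A_n)A_{n+1}^{r-1}=r\sum_{n<N}(A_N-A_n)(A_{n+1}^{r-1}-A_n^{r-1}).
\]
Here $A_{n+1}$ is $\F_n$-measurable and $\E[A_N-A_n|\F_n]\le s(f_n)\ind_{n<\sigma}$. Hence $\E[A_N^r]\le r\,\E[A_N^{r-1}\sup_{n<\sigma}s(f_n)]$, and we conclude by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
\textbf{Upper bound}: By Theorem~\ref{thm:known}(i), it suffices to prove $\E[W_n^p]\le n^{\alpha+o(1)}$. Let $M_n\coloneqq\max_{k\le n}\|\hW_k\|_\infty$.

\emph{Step 1: reduction to $M_n$.} Splitting the sum in $s(g)$ at time $T$ and using Minkowski's inequality,
\[
s(g)\le C_T\|g\|_2+\|g\|\,\E\Big[\Big(\sum_{k\ge T}\|\hW_k\|_2^2\Big)^{1/2}\Big].
\]
By Lemma~\ref{lem:over}(ii) and $\|g\|_2^2\le\|g\|\|g\|_\infty$, we get $s(g)\le\eps\|g\|+C_\eps\|g\|_\infty$ for every $\eps>0$. We apply Lemma~\ref{lem:garsia} with $\sigma=n$ and $r=p$. For small $\eps$, the term $\eps\|\max_{k\le n}W_k\|_{L^p}$ can be absorbed in the left side. Since $M_n\ge1$, we obtain
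\begin{equation}\label{eq:WM}
\E[W_n^p]\le C\,\E[M_n^p].
\end{equation}

\emph{Step 2: a flat initial condition.} Let $B_n\coloneqq[-2\sqrt n,2\sqrt n]^d\cap\Z^d$, and let $F$ be the indicator of $[-6\sqrt n,6\sqrt n]^d\cap\Z^d$. We show that
\begin{equation}\label{eq:flat}
h(F)\ge n^{1+d/2-o(1)}.
\end{equation}
The search for a favourable space-time cell used here follows \cite{J25,JL24}. For $k\le n$, the variable $\hW_k(B_n)$ has mean at least $3/4$ and is dominated by the integrable variable $W^*$. Hence
\begin{equation}\label{eq:stay}
\P(\hW_k(B_n)\ge1/2)\ge c\qquad\text{for all }k\le n.
\end{equation}
Let $x\in B_n$ and $1\le k\le n$. By time reversal, $F_k(x)$ stochastically dominates the product of $\hW_{k-1}(B_n)$ and an independent weight. So $\P(F_k(x)\ge1/2)\ge c_1$ for some $c_1>0$.

Fix $\eps>0$. By Theorem~\ref{thm:known}(i), there are $v>1$ and $m_0$ with $\P(M_{m_0}\ge v)\ge v^{-p-\eps}$. Restarting from the first site where the value $v$ is reached, we get $\P(M_{jm_0}\ge v^j)\ge v^{-j(p+\eps)}$ for all $j$. Take $j$ minimal with $u\coloneqq v^j\ge n^{d+2}$, and put $m\coloneqq jm_0=O(\log n)$. Then
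\[
u^{-p-\eps}\le\varrho\coloneqq\P(M_m\ge u)\le1/u.
\]
Consider the $N=n^{1+d/2-o(1)}$ points $(k,x)$ with $k\in m\Z\cap[1,n]$ and $x\in B_n\cap3m\Z^d$. Let $G_{k,x}$ be the event $\{M_m\ge u\}$ for the environment seen from $(k,x)$. These events are independent, and $G_{k,x}$ is independent of $\F_k$. Thus each event $G_{k,x}\cap\{F_k(x)\ge1/2\}$ has probability at least $c_1\varrho$, and any two of them occur together with probability at most $\varrho^2$. Since $N\varrho\to0$, their union has probability at least $c_1N\varrho/2$ for large $n$. On this union $\sup_k\|F_k\|_\infty\ge u/2$. Optional stopping for the non-negative martingale $h(F_k)$ gives $h(F)\ge cu^pN\varrho\ge cNu^{-\eps}$. As $u\le vn^{d+2}$ and $\eps$ is arbitrary, \eqref{eq:flat} follows.

\emph{Step 3: conclusion.} Let $g$ have finite support. Jensen's inequality gives $h(Dg)\le\E[h(g_1)]=h(g)$. By the local limit theorem for $X$, we have $D^ng+D^{n+1}g\ge cn^{-d/2}g(B_n)F$ for large $n$. Using convexity, \eqref{eq:flat} and translation invariance,
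\[
h(g)\ge h\big(\tfrac12(D^ng+D^{n+1}g)\big)\ge n^{-\alpha-o(1)}\max_yg(y+B_n)^p,
\]
where $o(1)$ does not depend on $g$. Restarting from the first site where $\hW_k(x)\ge t$ and using \eqref{eq:stay}, we see that $\P(\max_y\hW_n(y+B_n)\ge t/2)\ge c\,\P(M_n\ge t)$ for all $t>0$. Therefore
\[
h(\delta_0)=\E[h(\hW_n)]\ge n^{-\alpha-o(1)}\E[M_n^p],
\]
and \eqref{eq:WM} gives the upper bound.

\smallskip\textbf{Lower bound}: There is nothing to prove if $\alpha=0$, so assume $p>1+2/d$. Let $q\in(1+2/d,p)$ and $K_k(x)\coloneqq\|\hW_k(x)\|_{L^q}$. Minkowski's inequality gives $\|g_k(x)\|_{L^q}\le(K_k*g)(x)$. By Theorem~\ref{thm:known}(ii) and Young's inequality, for $k\ge1$,
\begin{equation}\label{eq:young}
\E[\|g_k\|_q^q]\le C\min\big\{\|g\|_q^q,\ \|g\|^qk^{-\frac d2(q-1)}\big\}.
\end{equation}
Note that $\frac d2(q-1)>1$. Using \eqref{eq:young} for one fixed $q\le2$, we find $\theta>0$ such that, whenever $\|g\|\le2$ and $\|g\|_\infty\le\eta\le1$,
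\[
s(g)^q\le\sum_{k\ge0}\E[\|g_k\|_q^q]\le C\sum_{k\ge0}\min\big\{\eta^{q-1},(1+k)^{-\frac d2(q-1)}\big\}\le C\eta^{q\theta}.
\]

Now let $\|g\|\le1$, and let $\sigma$ be the first time at which $\|g_k\|>2$ or $\|g_k\|_\infty>\eta$. By Lemma~\ref{lem:garsia}, $\E[\|g_\sigma\|^p\ind_{\|g_\sigma\|>2}]\le C_r\eta^{\theta r}$ for every $r\ge p$. Hence, by \eqref{eq:harm}, for any $q\in(1+2/d,p)$,
\[
h(g)\le C\,\E[\|g_\sigma\|^p]\le C\,\P\Big(\sup_k\|g_k\|_\infty>\eta\Big)+C_r\eta^{\theta r}\le C\eta^{-q}\sum_{k\ge0}\E[\|g_k\|_q^q]+C_r\eta^{\theta r}.
\]
We apply this to $g_m$ in place of $g$ and use \eqref{eq:young}. For $\|g\|\le1$ and $m\ge1$, this gives
\[
\E\big[h(g_m)\ind_{\|g_m\|\le1}\big]\le C\eta^{-q}m^{1-\frac d2(q-1)}+C_r\eta^{\theta r}.
\]
Given $\eps>0$, choose $\eta=m^{-\eps/(2p)}$, $q$ close to $p$ and $r$ large. We obtain, for all $m\ge0$,
\begin{equation}\label{eq:delay}
\sup_{\|g\|\le1}\E\big[h(g_m)\ind_{\|g_m\|\le1}\big]\le C_\eps(1+m)^{-\alpha+\eps}.
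\end{equation}
For each $m$ there is $v\in\{1,2,4,\dots\}$ with $\tau_{v/2}\le m<\tau_v$, and then both $W_{\tau_{v/2}}$ and $W_m$ are at most $v$. By the Markov property at $\tau_{v/2}$ and \eqref{eq:delay},
\[
n\,h(\delta_0)=\sum_{m=1}^n\E[h(\hW_m)]\le C_\eps\sum_vv^p\,\P(\tau_{v/2}\le n)\sum_{i=0}^n(1+i)^{-\alpha+\eps}.
\]
By Doob's inequality, the sum over $v$ is at most $C\,\E[W_n^p]$. This yields $\E[W_n^p]\ge n^{\kappa-o(1)}$. If $p>1+4/d$, then $\alpha>1$, the sum over $i$ is bounded for small $\eps$, and $\E[W_n^p]\ge cn$.
\end{proof}

\subsection{Negative moments}

We compare an environment conditioned to have a small partition function with a typical one, as in Talagrand's method (see \cite{CH02}), using Marton's sequential coupling \cite{M96}. Because this coupling respects the order of time, Lemma~\ref{lem:over}(ii) is the only overlap bound that we need.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
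Fix $n$ and $t$ with $\P(W_n\le e^{-t})=e^{-\EE}>0$. Order the sites $z=(k,x)$ with $1\le k\le n$ and $|x|_1\le k$ lexicographically. We construct two environments site by site, $\omega$ with law $\P(\cdot\,|W_n\le e^{-t})$ and $\omega'$ with law $\P$. Let $\rho_z\,\dd\P_0$ be the conditional law of $\omega_z$ given the earlier coordinates of $\omega$. Given the past of both environments, we sample $(\omega_z,\omega_z')$ from a maximal coupling of $\rho_z\,\dd\P_0$ and $\P_0$. By the chain rule for entropy,
\[
\E\Big[\sum_ze_z\Big]=\EE,\qquad\text{where }e_z\coloneqq\int\rho_z\log\rho_z\,\dd\P_0.
\]
Primes refer to $\omega'$, and $\mu'(z)\le1$ is the probability that the polymer of length $n$ in $\omega'$ visits $z$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
t\le-\log W_n(\omega)\le-\log W_n'+\beta\sum_z\mu'(z)(\omega_z'-\omega_z)^+.
\end{equation}

For the first claim let $\vartheta(w)\coloneqq w^-/\eps$ with $\eps>0$ arbitrary, and for the second let $\vartheta(w)\coloneqq\zeta(w^-)^2/2$. Let $A_z\coloneqq\{\rho_z(\omega_z)>e^{2+\vartheta(\omega_z)}\}$. Then $(\omega'_z-\omega_z)^+\le a_z+b_z$, where
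\[
a_z\coloneqq\ind_{\omega_z\ne\omega_z'}\big((\omega_z')^++\omega_z^-\ind_{A_z^c}\big),\qquad b_z\coloneqq\omega_z^-\ind_{A_z}.
\]
The function $\rho\log\rho-\rho+1$ is non-negative, and it is at least $\frac12\rho\log\rho$ for $\rho\ge e^2$. Hence
\begin{equation}\label{eq:wild}
\E\Big[\sum_z\vartheta(\omega_z)\ind_{A_z}\Big]\le2\EE.
\end{equation}
To bound $a_z$, write $\xi(w)\coloneqq e^{\beta w}/\E[e^{\beta\omega_0}]$ and use $\xi'_z\omega_z^-\le(\xi'_z)^2+(\omega_z^-)^2$. On $\{\omega_z\neq\omega_z'\}$, the variables $\omega_z'$ and $\omega_z$ have conditional densities $(1-\rho_z)^+$ and $(\rho_z-1)^+$. So the conditional expectation of $\xi_z'a_z$ given the sites before $z$ is at most
\begin{align*}
&\int(\xi w^++\xi^2)(1-\rho_z)^+\,\dd\P_0+\int(w^-)^2(\rho_z-1)^+\ind_{\rho_z\le e^{2+\vartheta}}\,\dd\P_0\\
&\qquad\le C_\vartheta\Big(\int(\sqrt{\rho_z}-1)^2\,\dd\P_0\Big)^{1/2}\le C_\vartheta\sqrt{e_z}.
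\end{align*}
Here we used $|\rho-1|=|\sqrt\rho-1|(\sqrt\rho+1)$, the Cauchy--Schwarz inequality and $\int(w^-)^4e^\vartheta\,\dd\P_0<\infty$. The last step is the bound of the squared Hellinger distance by the entropy.

For $z=(k,x)$, the product $W_n'\mu'(z)$ equals $D\hW'_{k-1}(x)\,\xi'_z$ times the partition function of $\omega'$ from $z$ to time $n$. The latter has mean one and is independent of both environments up to and including $z$. Consequently,
\begin{equation}\label{eq:cond}
\begin{split}
\E[W_n'\mu'(z)a_z\,|\,\text{sites before }z]&\le C_\vartheta\,D\hW'_{k-1}(x)\sqrt{e_z},\\
\E[W_n'\mu'(z)b_z\,|\,\text{sites up to }z]&=\hW'_k(x)\,b_z.
\end{split}
\end{equation}
We use the following elementary inequality of Lenglart type. Suppose that $Y_z\ge0$ and that $\E[Y_z|\mathcal G_z]\le y_z$, where $(y_z)$ is adapted to the filtration $(\mathcal G_z)$. Then, for every $s\ge0$,
\begin{equation}\label{eq:lenglart}
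\P\Big(\sum_zY_z>10s,\ \sum_zy_z\le s\Big)\le\frac1{10}.
\end{equation}
Indeed, the sum of the $Y_z$ over those $z$ with $\sum_{z'\le z}y_{z'}\le s$ has expectation at most $s$.

By \eqref{eq:WD} and Lemma~\ref{lem:over}(ii), there is $K$, independent of $n$, $t$ and $\vartheta$, such that each of the first two inequalities below fails with probability at most $1/10$:
\[
W_n'\ge\frac1K,\qquad\sum_{k\le n}\|\hW'_k\|_2^2\le K^2,\qquad\sum_ze_z\le10\EE,\qquad\sum_z\vartheta(\omega_z)\ind_{A_z}\le20\EE.
\]
The same is true of the last two, by Markov's inequality and \eqref{eq:wild}. When all four hold, the right sides of the first line of \eqref{eq:cond} sum to at most $C_\vartheta K\sqrt{10\EE}$. So \eqref{eq:lenglart} shows that, with probability at least $1/2$, all four hold and $\sum_z\mu'(z)a_z\le C_\vartheta\sqrt\EE$.

If $\vartheta(w)=w^-/\eps$, then on this event $\sum_z\mu'(z)b_z\le20\eps\EE$, and \eqref{eq:jensen} gives
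\[
t\le\log K+C_\eps\sqrt\EE+20\beta\eps\EE\le C'_\eps+21\beta\eps\EE.
\]
Thus $\sup_n\P(W_n\le e^{-t})\le C_\eps e^{-t/(21\beta\eps)}$ for every $\eps>0$, which proves the first claim.

If $\vartheta(w)=\zeta(w^-)^2/2$, then on the same event $\sum_zb_z^2\le40\EE/\zeta$. The right sides of the second line of \eqref{eq:cond} therefore sum to at most $C\sqrt\EE$. By \eqref{eq:lenglart}, with probability at least $2/5$ we also have $\sum_z\mu'(z)b_z\le C\sqrt\EE$. Now \eqref{eq:jensen} gives $t\le\log K+C\sqrt\EE$, which is the second claim.
\end{proof}

\end{document}
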